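\documentclass[a4paper,10pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{rem}{Remark}
\newtheorem{prop}{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\noindent\textbf{Proof}\ (of #1)\ }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{The Local Limit Theorem for Random Euclidean Isometries\\ with Finite Second Moment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use $L^2$ estimates on spheres in Fourier space to study products of independent random isometries of $\RR^n$. We prove that every probability measure on the isometry group with a finite second moment satisfies a local limit theorem. The theorem holds on the group itself and is uniform in the location of the test function. It needs no density, symmetry, spectral gap or Diophantine condition. As a consequence, Varj\'u's local limit theorem for non-degenerate walks on $\RR^n$, known in general under a moment of order greater than $n^2+3n$, holds under a moment of order $2$, which is optimal. We also give a pointwise Gaussian bound for the characteristic function, and a walk for which this bound does not extend to all directions.
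\end{abstract}

\section{Introduction}

In \cite{AK} Arnold and Krylov studied the equidistribution of a point moved by a sequence of rotations, and asked what happens for isometries of Euclidean space. Let $X_1,X_2,\dots$ be independent isometries of $\RR^n$ with law $\mu$, and let
\[ Z_l=X_1X_2\cdots X_l . \]
The point $Z_l(x_0)$ has the law of the position of $x_0$ after $l$ random moves. On the scale $\sqrt l$ it obeys a central limit theorem \cite{Tut,Roy,Varju}. The local limit problem asks for the law of $Z_l$ on the scale $1$. For translations it was solved by Stone \cite{Stone}, under a finite second moment.

\medskip

Kazhdan \cite{Kaz} and Guivarc'h \cite{Gui} proved equidistribution theorems in the plane, where rotations commute. In higher dimension, Baldi, Bougerol and Cr\'epel \cite{BBC} needed an absolute continuity assumption, and Conze and Guivarc'h \cite{CG} needed a spectral gap for the rotations. The closest result to ours is due to Varj\'u \cite{Varju}. He proved the local limit theorem for $Z_l(x_0)$ for non-degenerate walks with a finite moment of order greater than $n^2+3n$. He also showed that two moments suffice under further conditions on the rotation parts, for instance when they generate a dense subgroup of $SO(n)$. Much finer scales were reached in \cite{LV} under a spectral gap. To our knowledge, the local limit theorem under a second moment has remained open for general rotation groups, both on $\RR^n$ and on the isometry group. We prove it in both settings.

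\medskip

Our approach resembles the way Tossounian \cite{Tos} treats the Kac model. An average of rotations commutes with the Fourier transform, so it acts separately on each sphere in frequency space. One applies an $L^2$ contraction on each sphere. Low moments of the measure bound the derivatives of its Fourier transform, and these bounds control what the $L^2$ norm misses: the values at single points, and the behavior as the radius goes to zero. We work with a vector-valued transform, and use the cap argument of \cite{Tos} for the pointwise bound in Theorem \ref{Th:point}.

\medskip

For isometries, $L^2$ estimates on spheres go back to \cite{CG,Varju}. In particular, the replacement of a spectral gap by an estimate for Lipschitz functions, obtained from the Solovay--Kitaev construction, is Varj\'u's idea. Proposition \ref{prop:gap} is a vector-valued version of his estimate.

\medskip

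The difficulty lies in the directions that are fixed by the identity component of the rotation group. There the characteristic function has resonances which decay only polynomially in $l$; see Section \ref{sec:example}. We therefore take the Fourier transform only in the remaining directions, and use positivity in the fixed ones. This gives Proposition \ref{prop:smooth}, which is the main new estimate. It involves only a first moment of the initial datum, and it replaces all higher order Taylor expansions.

\medskip

We write an isometry as $g(x)=\theta(g)x+v(g)$ and assume throughout that $\EE|v(X_1)|^2<\infty$. We use the following notation.

\begin{itemize}
\item $\Gamma$ is the group generated by $\supp\mu$. $K$ is the closure of $\theta(\Gamma)$, $K^\circ$ is its identity component, and $S=[K^\circ,K^\circ]$. The group $S$ is compact, connected and semisimple, possibly trivial.
\item A \emph{word} is a product $x_1^{\pm1}\cdots x_q^{\pm1}$ with letters $x_i\in\supp\mu$. It is \emph{balanced} if its exponents add up to zero. The balanced words form a normal subgroup $\Gamma_0$ of $\Gamma$, whose closure we call $H$. We fix $\gamma\in\supp\mu$. Then $Z_l\in\gamma^lH$.
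\item We choose the origin so that $v_0=\EE v(X_1)$ is fixed by $K$. This is possible because moving the origin to $z$ adds $(\EE\theta(X_1)-I)z$ to the mean, and the range of $\EE\theta(X_1)-I$ is the orthogonal complement of the $K$-fixed vectors.
\item $\Sigma=\int_K\kappa\,\mathrm{Cov}(v(X_1))\,\kappa^T\,d\kappa$. Its range is $V$, $D=\dim V$, and $p$ is the centered Gaussian density on $V$ with covariance $\Sigma$.
\item $U$ is the space of $K^\circ$-fixed vectors in $V$, and $W$ is its orthogonal complement in $V$. Both are $K$-invariant. We put $a=\dim W$ and $b=\dim U$. Subscripts $W$ and $U$ denote components.
\item $\Sph$ is the unit sphere of $W$, with its uniform probability measure. The Fourier transform is $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)\,dx$, and the \emph{spectrum} of $f$ is the support of $\hat f$.
\end{itemize}

All results are stated in Section \ref{sec:results}. Section \ref{sec:gap} proves the contraction on spheres, and Section \ref{sec:point} turns it into a pointwise bound. Section \ref{sec:smooth} proves the smoothing estimate, and Section \ref{sec:llt} deduces the local limit theorems. Section \ref{sec:example} contains the resonant walk, and Section \ref{sec:conc} some concluding remarks.

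\section{Results}\label{sec:results}

The translation by $v_0$ commutes with $\Gamma$. Subtracting $v_0$ from every step therefore shifts $Z_l$ by $-lv_0$ and changes none of $K$, $H$, $\Sigma$. We assume $v_0=0$ everywhere, except in the statements of Theorems \ref{Th:group} and \ref{Th:space}. Then $\Gamma\subset K\ltimes V$. Moreover, $Z_l(0)=\sum_{j\le l}\theta(Z_{j-1})v(X_j)$ is a martingale, so
\begin{equation}\label{eq:moment}
\EE|Z_l(0)|^2=l\,\EE|v(X_1)|^2 .
\end{equation}

We begin with the contraction. Let $\pi$ be a unitary representation of $K\ltimes V$ on a Hilbert space $\HH$. Suppose that $\pi$ is trivial on the translations by $W$, and that $\|\pi(s)-\pi(s')\|\le L|s-s'|$ for $s,s'\in S$. For $r>0$ define a unitary representation on $L^2(\Sph;\HH)$ by
\[ \rho_r(g)\varphi(\omega)=e^{-ir\omega\cdot v(g)}\,\pi(g)\,\varphi(\theta(g)^{-1}\omega). \]
For any representation $\rho$ we write $\rho(\mu)=\EE\rho(X_1)$.

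\begin{prop}[Contraction on spheres]\label{prop:gap}
Let $W\neq\{0\}$ and $R\ge1$. There are positive constants $m\in\mathbb N$, $c$, $A$, $\Lambda_0$, depending only on $\mu,R,L$, with the following property. Let $0<r\le R$ and $\Lambda\ge\Lambda_0$, and suppose that the functions $\rho_r(\mu)^j\varphi$, $0\le j\le m$, have Lipschitz constants at most $\Lambda\|\varphi\|$. Then
\[ \|\rho_r(\mu)^m\varphi\|\le\big(1-c\min\{r^2,(\log\Lambda)^{-A}\}\big)\|\varphi\| . \]
\end{prop}

The cap argument of \cite{Tos} converts this into a pointwise bound.

\begin{Th}\label{Th:point}
Let $x_0\in V$ and $R,B\ge1$. There are $c,C>0$ such that for all $l\ge1$ and all $\xi\in V$ with $|\xi_W|\le R$,
\[ \big|\EE e^{-i\xi\cdot Z_l(x_0)}\big|\le Ce^{-cl|\xi_W|^2}+Cl^{-B}. \]
\end{Th}

Theorem \ref{Th:point} gives no decay along $U$. The next proposition supplies the missing factor $l^{-b/2}$. Let $\tau$ be a finite dimensional unitary representation of $K$. For a function $\Phi$ on $V$ with values in the space of $\tau$, put
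\[ \lambda(g)\Phi(x)=\tau(\theta(g))\Phi(g^{-1}x),\qquad \Phi_l=\lambda(\mu)^l\Phi,\qquad \bar\Phi(y)=\int_W\Phi(w+y)\,dw\quad(y\in U). \]

\begin{prop}[Smoothing]\label{prop:smooth}
For every $R\ge 1$ there is $C=C(\mu,\tau,R)$ such that every $\Phi\in L^1(V)$ with spectrum in $\{|\xi|\le R\}$ satisfies, for all $l\ge1$,
\begin{equation}\label{eq:smooth}
\|\Phi_l\|_\infty\le C\,l^{-D/2}\Big(\|\bar\Phi\|_{L^1(U)}+l^{-1/2}\big\||x|\Phi\big\|_{L^1(V)}\Big).
\end{equation}
\end{prop}

We can now state the main theorem. The group $H$ is unimodular, since for every isometry $g$ all eigenvalues of $\mathrm{Ad}(g)$ have modulus one.

\begin{Th}[Local limit theorem on the group]\label{Th:group}
Let $\mu$ be any probability measure on the isometry group of $\RR^n$ with finite second moment. There is a Haar measure $m_H$ on $H$ such that for every $F\in C_c(H)$,
\[ \lim_{l\to\infty}\ \sup_{g\in\gamma^lH}\left|\,l^{D/2}\,\EE F(g^{-1}Z_l)-p\Big(\frac{g(0)-lv_0}{\sqrt l}\Big)\int_HF\,dm_H\right|=0 . \]
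\end{Th}

For example, let $n\ge3$ and let $\Gamma$ be dense in the group of orientation preserving isometries. That group is perfect, so it equals $H$. The theorem then says that $l^{n/2}\mu^{*l}$ converges vaguely to a Haar measure.

\begin{Th}[Local limit theorem on $\RR^n$]\label{Th:space}
Suppose in addition that $H$ acts transitively on $\RR^n$. Then $V=\RR^n$, and for every $x_0\in\RR^n$ and $f\in C_c(\RR^n)$,
\[ \lim_{l\to\infty}\ \sup_{x\in\RR^n}\left|\,l^{n/2}\,\EE f(Z_l(x_0)-x)-p\Big(\frac{x-lv_0}{\sqrt l}\Big)\int f\right|=0 . \]
\end{Th}

\begin{rem}
A walk is called non-degenerate in \cite{Varju} if there is no proper closed set $E$ and isometry $\gamma'$ such that $Z_l(x_0)\in\gamma'^{\,l}E$ almost surely for all $l$. Since $H(x_0)$ is closed and $Z_l(x_0)\in\gamma^lH(x_0)$, non-degeneracy implies that $H$ is transitive. The moment assumption cannot be weakened. Already for translations, the conclusion of Theorem \ref{Th:space} implies a central limit theorem with normalization $\sqrt l$, which forces a finite second moment.
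\end{rem}

\section{Proof of Proposition \ref{prop:gap}}\label{sec:gap}

A vector that is hardly contracted is almost invariant under many balanced words. The first lemma makes this precise when $\mu$ may have no atoms.

\begin{lem}\label{lem:words}
Fix finitely many balanced words, and a neighborhood $O_x$ of each letter $x$ occurring in them. There are an even integer $m$ and a constant $C_0$ with the following property. Let $\rho$ be a unitary representation of $K\ltimes V$, let $\varphi_j=\rho(\mu)^j\varphi$, and let $\eps^2=\|\varphi_0\|^2-\|\varphi_m\|^2$. Then each letter $x$ can be replaced by some $x'\in O_x\cap\supp\mu$ so that each of the resulting products $h$ satisfies
\[ \|\rho(h)\varphi_{m/2}-\varphi_{m/2}\|\le C_0\eps . \]
\end{lem}

\pf{Lemma \ref{lem:words}} Let $m$ be twice the length of the longest word. Since $\varphi_{j+1}$ is the mean of $\rho(X_1)\varphi_j$, we have
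\[ \EE\sum_{j<m}\|\rho(X_1)\varphi_j-\varphi_{j+1}\|^2=\eps^2 . \]
So there is $x'\in O_x\cap\supp\mu$ for which the sum is at most $\eps^2/\mu(O_x)$. Up to an error $\eps\mu(O_x)^{-1/2}$, the operator $\rho(x')$ maps $\varphi_j$ to $\varphi_{j+1}$, and its inverse maps $\varphi_{j+1}$ to $\varphi_j$. Apply the letters of a word one at a time, starting from $\varphi_{m/2}$. The index stays in $[0,m]$ and ends at $m/2$, and the errors add. \done

Next we identify the elements that commutators can reach. Let $\Gamma_1=\{g\in\Gamma:\theta(g)\in K^\circ\}$, a normal subgroup of finite index, and let $\Gamma_2=[\Gamma_1,\Gamma_1]$. We use Bieberbach's theorem that a discrete group of Euclidean isometries has an abelian subgroup of finite index \cite[Chapter 5]{Rat}.

\begin{lem}\label{lem:dense}
$\Gamma_2$ is a dense subgroup of $N=S\ltimes W$.
\end{lem}

\pf{Lemma \ref{lem:dense}} The group $\Gamma_1$ acts on $U$ by translations, and $\theta(\Gamma_1)$ is dense in $K^\circ$. Hence $\Gamma_2\subset N$, and $\theta(\Gamma_2)$ is dense in $S$. Let $N'$ be the closure of $\Gamma_2$, and let $W'$ be the group of translations in $N'$. It is closed and $K$-invariant. Its quotient by its identity component is discrete, and hence is fixed by $K^\circ$. Since $K^\circ$ fixes no nonzero vector in any quotient of $W$ by an invariant subspace, $W'$ is a subspace.

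Let $W''$ be the orthogonal complement of $W'$ in $W$, and let $J$ be the image of $N'$ in $S\ltimes W''$. The group $J$ is closed, and $\theta$ is injective on it. Its Lie algebra is mapped isomorphically onto a subalgebra of the Lie algebra of $S$. This subalgebra is an ideal, because $\theta(J)$ is dense in $S$. So $J^\circ$ is compact and semisimple, and $S_1=\theta(J^\circ)$ is a closed normal subgroup of $S$.

For the moment, put the origin of $W''$ at a fixed point of $J^\circ$. Then $J^\circ=S_1$, and $J$ preserves the space $E$ of $S_1$-fixed vectors in $W''$. Thus $J/S_1$ is a discrete subgroup of $(S/S_1)\ltimes E$, and the latter embeds as a closed subgroup in the isometry group of some Euclidean space. By Bieberbach's theorem, the connected semisimple group $S/S_1$ has a dense abelian subgroup, so it is trivial. Therefore $\theta(J^\circ)=S$, and $J=J^\circ$ by injectivity.

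The fixed point set of $J$ is a nonempty affine subspace of $W''$. It is invariant under the action of $\Gamma$ on $W''$, and $\Gamma_1$ acts on it through an abelian group. On its direction space, $K^\circ$ acts through a torus with no nonzero fixed vector. So some element of $\Gamma_1$ has exactly one fixed point in this affine subspace, and by commutativity all of $\Gamma_1$ fixes that point. Hence $\Gamma$ has a finite orbit in $W''$, and fixes its barycenter $z$.

In the original coordinates this says that $v(X_1)_{W''}=z-\theta(X_1)z$. Taking the mean gives $\EE\theta(X_1)z=z$. So $z$ is fixed by $K$, and $z=0$. Then $\Sigma$ vanishes on $W''$, which forces $W''=\{0\}$. Thus $N'\supset W$ and $N'=N$. \done

\pf{Proposition \ref{prop:gap}} Let $\|\varphi\|=1$. We write elements of $N$ as $(s,w)$ and use the distance $|s-s'|+|w-w'|$. Let $W_1$ be the orthogonal complement in $W$ of the $S$-fixed vectors. Then $N_1=S\ltimes W_1$ is the commutator subgroup of $N$, and its Lie algebra is spanned by brackets. By Lemma \ref{lem:dense}, $[\Gamma_2,\Gamma_2]$ is dense in $N_1$. Fix a compact neighborhood $\mathcal C$ of $S$ in $N_1$ and an orthonormal basis $e_1,\dots,e_a$ of $W$. Put $t=1/(2R)$. Let $\delta>0$ be small, depending only on $\mu$ and $R$.

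\medskip
\emph{Step 1: almost invariant elements.} Choose finitely many elements of $\Gamma_2$ that approximate every point of $S$, and every translation $te_i$, to within $\delta/2$. Choose finitely many elements of $[\Gamma_2,\Gamma_2]$ that approximate every point of $\mathcal C$ to within $\delta/2$. Write them as products of commutators, respectively of commutators of such products, of words belonging to $\Gamma_1$. These are balanced words. Since $K^\circ$ is open in $K$, a small change of the letters keeps them in $N$, respectively in $N_1$.

Apply Lemma \ref{lem:words} with $\rho=\rho_r$. This fixes $m$ and $C_0$. Put
\[ \psi=\varphi_{m/2},\qquad \Delta(h)=\|\rho_r(h)\psi-\psi\| . \]
We have $\Delta(h^{-1})=\Delta(h)$ and $\Delta(hh')\le\Delta(h)+\Delta(h')$. Call $h$ \emph{good} if $\Delta(h)\le C_0\eps$. Every point of $S$ is within $\delta$ of a good element of $N$, and every point of $\mathcal C$ is within $\delta$ of a good element of $N_1$. There are also good elements $(s_i,w_i)\in N$ within $\delta$ of $(I,te_i)$. We may assume $\eps\le1/2$, so that $\|\psi\|\ge3/4$.

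\medskip
\emph{Step 2: the Solovay--Kitaev iteration} (see \cite{DN}). Suppose that every point of $\mathcal C$ is within $\eta$ of some $h\in N_1$ with $\Delta(h)\le M$, where $\eta$ is small. Fix a basis $[P_i,P_i']$, $i\le q$, of the Lie algebra of $N_1$. Given $g\in\mathcal C$ and its approximant $h$, write
\[ h^{-1}g=\exp\sum_i t_i[P_i,P_i'],\qquad |t_i|\le C\eta . \]
Let $x_i$ and $y_i$ be approximants of $\exp(\mathrm{sgn}(t_i)|t_i|^{1/2}P_i)$ and $\exp(|t_i|^{1/2}P_i')$. By the Campbell--Hausdorff formula, $h\prod_ix_iy_ix_i^{-1}y_i^{-1}$ is within $C\eta^{3/2}\le\eta^{5/4}$ of $g$. Its value of $\Delta$ is at most $(4q+1)M$.

Start from $(\eta,M)=(\delta,C_0\eps)$ and iterate until $\eta\le\Lambda^{-2}$. This takes $O(\log\log\Lambda)$ rounds. On compact subsets of $N$ the function $\Delta$ is $C\Lambda$-Lipschitz, by the assumptions on $\psi$ and $\pi$. Hence, with $Q=(\log\Lambda)^{A_1}$ for a suitable $A_1\ge1$,
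\begin{equation}\label{eq:SK}
\Delta(s)\le CQ\eps+C/\Lambda\qquad\text{for all }s\in S .
\end{equation}

\medskip
\emph{Step 3: the case $r\ge Q^{-2}$.} The translation by $w_i$ equals $(s_i,w_i)s_i^{-1}$, so it also satisfies \eqref{eq:SK}. It acts as multiplication by $e^{-ir\omega\cdot w_i}$. For small $\delta$ we have $|r\omega\cdot w_i|\le1$ and $\sum_i(\omega\cdot w_i)^2\ge t^2/4$ on $\Sph$. Therefore $r\le CQ\eps+C/\Lambda$. If $\Lambda_0$ is large, this gives $\eps\ge cQ^{-3}$.

\medskip
\emph{Step 4: the case $r<Q^{-2}$.} Suppose that $\eps\le\beta r$, where $\beta\le1$ is a small constant. Write $\psi=\psi_0+\psi_1$, where $\psi_0$ is the average of $\rho_r(s)\psi$ over $S$. By \eqref{eq:SK}, $\|\psi_1\|\le C/Q$, and so $\|\psi_0\|\ge1/2$. For $|w|\le1$,
\[ \rho_r(s,w)\psi-\psi=(\rho_r(s)-I)\psi_1-ir(\omega\cdot w)\psi_0+O(r^2+r/Q). \]
Let $\Pi$ be the projection onto the isotypic components of those irreducible representations of $S$ that occur in $W\otimes\mathbb C$. It commutes with $S$, and it fixes $(\omega\cdot w)\psi_0$ because $\psi_0$ is $S$-invariant. Only finitely many representations are involved. So on the range of $\Pi$ we have $\|\rho_r(s)-\rho_r(s')\|\le C_1|s-s'|$, with $C_1$ depending only on $S$ and $W$.

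Put $\chi=\Pi\psi_1/r$. If $\beta$ is small and $\Lambda_0$ is large, every good $(s,w)\in N$ with $|w|\le1$ satisfies
\begin{equation}\label{eq:cob}
\|(\rho_r(s)-I)\chi-i(\omega\cdot w)\psi_0\|\le C_0\beta+C/Q\le\delta .
\end{equation}
Apply this to a good element near $s'\in S$. We get $\|(\rho_r(s')-I)\chi\|\le C_1\delta\|\chi\|+2\delta$. The average of $\rho_r(s')\chi$ over $S$ is zero, so $\|\chi\|\le4\delta$ provided $C_1\delta\le1/2$. Now apply \eqref{eq:cob} to $(s_i,w_i)$. We get $t\|(\omega\cdot e_i)\psi_0\|\le10\delta$. Summing the squares over $i$ gives $t/2\le10\delta\sqrt a$, which is false for small $\delta$. Hence $\eps>\beta r$.

\medskip
In both cases $\eps\ge c\min\{r,Q^{-3}\}$. Since $\|\varphi_m\|\le1-\eps^2/2$, the proposition follows with $A=6A_1$. \done

\section{Proof of Theorem \ref{Th:point}}\label{sec:point}

We first iterate Proposition \ref{prop:gap}.

\begin{lem}\label{lem:iter}
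Let $B\ge1$, $0<r\le R$ and $\varphi_j=\rho_r(\mu)^j\varphi$. Suppose that the norms and Lipschitz constants of $\varphi_0,\dots,\varphi_l$ are at most $l^B$. If $l\ge l_0(\mu,R,L,B)$, then
\[ \|\varphi_l\|\le Ce^{-clr^2}\|\varphi_0\|+l^{-B}, \]
where $c$ and $C$ depend only on $\mu,R,L$.
\end{lem}

\pf{Lemma \ref{lem:iter}} The norms do not increase, so we may assume that all of them are at least $l^{-B}$. Then Proposition \ref{prop:gap}, with $\Lambda=l^{2B}$, applies to each block of $m$ steps. The total factor is at most $C\exp(-cl\min\{r^2,(2B\log l)^{-A}\})$. For large $l$ this is at most $Ce^{-clr^2}+l^{-2B}$. \done

The group $K$ acts on $U$ through a finite group $\bar K$. For $\zeta\in U$, define a finite dimensional unitary representation, on the functions from $\bar K$ to the space of $\tau$, by
\begin{equation}\label{eq:pi}
\pi_\zeta(g)\phi(\kappa)=e^{-i\kappa\zeta\cdot v(g)}\,\tau(\theta(g))\,\phi(\theta(g)^{-1}\kappa).
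\end{equation}

\pf{Theorem \ref{Th:point}} We may assume that $r=|\xi_W|>0$ and that $l$ is large. Let $\nu_l$ be the law of $Z_l(x_0)$. Take $\tau$ trivial and $\pi=\pi_{\xi_U}$, so that $L=0$. The functions
\[ \varphi_l(\omega)(\kappa)=\hat\nu_l(r\omega+\kappa\xi_U) \]
satisfy $\varphi_{l+1}=\rho_r(\mu)\varphi_l$. By \eqref{eq:moment}, the Lipschitz constant of $\varphi_l$ is at most $Cr\sqrt l$. Lemma \ref{lem:iter} gives $\|\varphi_l\|\le Ce^{-clr^2}+l^{-B'}$ for any fixed $B'\geq 1$.

Let $M$ be the maximum of $|\varphi_l|$ on $\Sph$. Then $|\varphi_l|\ge M/2$ on a cap of radius $cM/(1+r\sqrt l)$ around a point where the maximum is attained. Integrating over this cap gives
\[ M^{a+1}\le C(1+r\sqrt l)^{a-1}\|\varphi_l\|^2 . \]
The factor $(1+r\sqrt l)^{a-1}$ is absorbed by decreasing $c$ and taking $B'$ large. \done

\section{Proof of Proposition \ref{prop:smooth}}\label{sec:smooth}

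We need the central limit theorem. It is well known \cite{Tut,Roy,Varju}, and we include the short proof.

\begin{lem}\label{lem:clt}
The law of $Z_l(0)/\sqrt l$ converges weakly to $p(x)\,dx$.
\end{lem}

\pf{Lemma \ref{lem:clt}} Put $\Theta_j=\theta(Z_j)$ and $\Sigma_1=\mathrm{Cov}(v(X_1))$. The increments of the martingale $Z_l(0)$ have identically distributed norms, so Lindeberg's condition holds. Their conditional covariances are $\Theta_{j-1}\Sigma_1\Theta_{j-1}^T$. The matrix $\Sigma_1-\Sigma$ is orthogonal to all $K$-invariant matrices, so it equals $M-\EE[\Theta_1M\Theta_1^T]$ for some matrix $M$. Therefore $\sum_{j\le l}\Theta_{j-1}\Sigma_1\Theta_{j-1}^T-l\Sigma$ is a martingale with bounded increments plus a bounded term. It is $O(\sqrt l)$ in $L^2$, and the martingale central limit theorem \cite{HH} applies. \done

Every $g\in K\ltimes V$ acts on $U$ by $y\mapsto\theta(g)y+v(g)_U$. We write $gy$ for this action.

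\begin{lem}\label{lem:U}
There is $r_0\in(0,1]$ such that for all $y,y',\zeta\in U$ with $|\zeta|\le r_0$, and all $l\ge1$,
\begin{equation}\label{eq:U}
|\EE e^{-i\zeta\cdot Z_ly}|\le Ce^{-cl|\zeta|^2},\qquad \PP(|Z_ly-y'|\le1)\le Cl^{-b/2}.
\end{equation}
\end{lem}

\pf{Lemma \ref{lem:U}} The elements of $\Gamma_0$ that act on $U$ by translations form a subgroup of finite index. Their translation vectors span a $K$-invariant subspace $U'$, because $\Gamma_0$ is normal in $\Gamma$. On the orthogonal complement of $U'$ in $U$, the group $\Gamma_0$ acts through a finite group. Since $Z_l\in\gamma^l\Gamma_0$, the corresponding component of $Z_l(0)$ takes a bounded number of values. Lemma \ref{lem:clt} then shows that $U'=U$.

So there are balanced words that act on $U$ as the translations by a basis $u_1,\dots,u_b$. Since $\bar K$ is finite, they remain translations, by a nearby basis, after a small change of the letters. Apply Lemma \ref{lem:words} to $\pi_\zeta$ with $\tau$ trivial. For small $|\zeta|$ and all $\kappa$ we have $\sum_i|e^{-i\kappa\zeta\cdot u_i}-1|^2\ge c|\zeta|^2$. Hence $\|\pi_\zeta(\mu)^m\|\le1-c|\zeta|^2$.

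Applying the powers of $\pi_\zeta(\mu)$ to $\phi(\kappa)=e^{-i\kappa\zeta\cdot y}$ gives the first inequality. The second follows by testing against a nonnegative function that is positive at $0$ and has spectrum in $\{|\zeta|\le r_0\}$. \done

There is a function $G(y)=C_R(1+|y|)^{-b-1}$ such that $|\psi|\le G*|\psi|$ for every Hilbert space valued $\psi\in L^1(U)+L^2(U)$ with spectrum in $\{|\zeta|\le R\}$. To see this, convolve $\psi$ with a Schwartz function whose Fourier transform is $1$ on that ball. Put
\[ G_j(y,y')=\EE G(Z_j^{-1}y-y')=\EE G(y-Z_jy'). \]
By \eqref{eq:U}, $G_j\le Cj^{-b/2}$. The integral of $G_j$ in either variable is $\|G\|_1$. So the operator with kernel $G_j$ satisfies
\begin{equation}\label{eq:kernel}
\|G_j\|_{L^1\to L^\infty}\le Cj^{-b/2},\qquad \|G_j\|_{L^1\to L^2}+\|G_j\|_{L^2\to L^\infty}\le Cj^{-b/4}.
\end{equation}

\pf{Proposition \ref{prop:smooth}} If $W=\{0\}$, the claim is the first bound in \eqref{eq:kernel}. Otherwise, normalize $\Phi$ so that the bracket in \eqref{eq:smooth} equals $1$. For $\xi\in W$ and $y\in U$ define the partial Fourier transform
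\[ \tilde\Phi(\xi,y)=\int_We^{-i\xi\cdot w}\Phi(w+y)\,dw . \]
It vanishes for $|\xi|>R$, and as a function of $y$ it has spectrum in $\{|\zeta|\le R\}$. These properties are preserved by the evolution, which is
\begin{equation}\label{eq:evol}
\tilde\Phi_k(\xi,y)=\EE\Big[e^{-i\xi\cdot v(Z_k)}\,\tau(\theta(Z_k))\,\tilde\Phi\big(\theta(Z_k)^{-1}\xi,\,Z_k^{-1}y\big)\Big].
\end{equation}
For $|\xi|=r$ we have
\[ |\tilde\Phi(\xi,y)|\le M_r(y):=|\bar\Phi(y)|+r\int_W|w||\Phi(w+y)|\,dw,\qquad \|M_r\|_{L^1(U)}\le1+r\sqrt l . \]
By Fourier inversion this proves \eqref{eq:smooth} for bounded $l$, so we assume that $l$ is large.

Fix $0<r\le R$. Let $\HH$ be the $L^2$ space on $U$ with values in the space of $\tau$, and let $\pi(g)\psi(y)=\tau(\theta(g))\psi(g^{-1}y)$. The group $S$ acts on $\HH$ through $\tau$ alone, so $\pi$ is admissible in Proposition \ref{prop:gap}. By \eqref{eq:evol}, the functions $\varphi_k(\omega)=\tilde\Phi_k(r\omega,\cdot)$ satisfy $\varphi_{k+1}=\rho_r(\mu)\varphi_k$.

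As a map into $L^1(U)$, the function $\xi\mapsto\tilde\Phi(\xi,\cdot)$ is bounded by $1+R\sqrt l$ and has Lipschitz constant at most $\sqrt l$. For functions with spectrum in a fixed ball, the $L^1$ norm controls the $L^2$ norm. So \eqref{eq:moment} and \eqref{eq:evol} show that, for $k\le l$, the norm and Lipschitz constant of $\varphi_k$ are at most $Cl$.

Let $j=\lfloor l/3\rfloor$. We divide the $l$ steps into three blocks. In the first block we discard the phases in \eqref{eq:evol}. This gives $|\tilde\Phi_j(r\omega,\cdot)|\le G_jM_r$, so that by \eqref{eq:kernel}
\[ \|\varphi_j\|\le Cl^{-b/4}(1+r\sqrt l). \]
In the second block we use Lemma \ref{lem:iter} with $B=D+2$:
\[ \|\varphi_{2j}\|\le Ce^{-clr^2}\|\varphi_j\|+Cl^{-D-2}. \]
In the third block we put $\psi(y)=\tilde\Phi_{2j}(r\,\cdot\,,y)$, regarded as a function on $U$ with values in $L^2(\Sph)$. The phases and rotations in \eqref{eq:evol} preserve the norm of $L^2(\Sph)$. So Minkowski's inequality and \eqref{eq:kernel} give, for every $y$,
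\[ \|\tilde\Phi_l(r\,\cdot\,,y)\|_{L^2(\Sph)}\le\EE|\psi(Z_{l-2j}^{-1}y)|\le(G_{l-2j}|\psi|)(y)\le Cl^{-b/4}\|\varphi_{2j}\| . \]
Fourier inversion in $W$ now yields
\[ \|\Phi_l\|_\infty\le Cl^{-b/2}\int_0^R(1+r\sqrt l)\,e^{-clr^2}r^{a-1}\,dr+Cl^{-D-2}\le Cl^{-D/2}. \]
\done

\section{Proof of Theorems \ref{Th:group} and \ref{Th:space}}\label{sec:llt}

We apply Proposition \ref{prop:smooth} after letting the walk run for $k$ steps. During these steps the first term in \eqref{eq:smooth} becomes small, while the second stays under control. Indeed, by \eqref{eq:moment},
\begin{equation}\label{eq:first}
\big\||x|\Phi_k\big\|_1\le\big\||x|\Phi\big\|_1+C\sqrt k\,\|\Phi\|_1 .
\end{equation}
The map $\Phi\mapsto\bar\Phi$ intertwines $\lambda$ with the corresponding action on $U$. For a function $\psi$ on $U$, we split the integral at a radius $T$, apply the Cauchy--Schwarz inequality inside, and optimize in $T$. This gives the implication
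\begin{equation}\label{eq:L1}
\|\psi\|_2\le\eta k^{-b/4}\ \text{ and }\ \big\||y|\psi\big\|_1\le C\sqrt k\quad\Longrightarrow\quad\|\psi\|_1\le C'\eta^{2/(b+2)} .
\end{equation}

Fix a radial Schwartz function $f^*\ge0$ on $V$ with $f^*(0)>0$, $\int f^*=1$ and spectrum in $\{|\xi|\le r_0\}$. With $\tau$ trivial we have $f^*_l(x)=\EE f^*(x-Z_l(0))$. Proposition \ref{prop:smooth} therefore gives
\begin{equation}\label{eq:upper}
\sup_{x\in V}\PP(|Z_l(0)-x|\le1)\le Cl^{-D/2}.
\end{equation}
We first prove the local limit theorem for this one function.

\begin{lem}\label{lem:one}
$\sup_{x\in V}|l^{D/2}f^*_l(x)-p(x/\sqrt l)|\to0$ as $l\to\infty$.
\end{lem}

\pf{Lemma \ref{lem:one}} Write $f^{(s)}(x)=s^{-D}f^*(x/s)$. Fix $\delta\in(0,1/2)$, and for large $l$ put
\[ s=\delta\sqrt l,\qquad k=\lfloor\delta l\rfloor,\qquad \Psi=\lambda(\mu)^k(f^*-f^{(s)}). \]
By \eqref{eq:first}, $\||x|\Psi\|_1\le C\sqrt k$. The Fourier transform of $\bar\Psi$ at $\zeta\in U$ is
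\[ \big(\hat f^*(\zeta)-\hat f^*(s\zeta)\big)\,\EE e^{-i\zeta\cdot Z_k(0)} . \]
It vanishes for $|\zeta|>r_0$, and by \eqref{eq:U} it is bounded by $Cs|\zeta|e^{-ck|\zeta|^2}$. So $\|\bar\Psi\|_2\le C\sqrt\delta\,k^{-b/4}$, and \eqref{eq:L1} gives $\|\bar\Psi\|_1\le C\delta^{1/(b+2)}$. We apply Proposition \ref{prop:smooth} to $\Psi$ for the remaining $l-k$ steps, and obtain
\[ l^{D/2}\|f^*_l-f^{(s)}_l\|_\infty\le C\delta^{1/(b+2)}, \]
with $C$ independent of $\delta$. On the other hand,
\[ l^{D/2}f_l^{(s)}(x\sqrt l)=\EE f^{(\delta)}\big(x-Z_l(0)/\sqrt l\big). \]
By Lemma \ref{lem:clt} this converges to $(f^{(\delta)}*p)(x)$, uniformly in $x$. Now let $\delta\to0$. \done

The last lemma shows that the local limit is invariant under $H$.

\begin{lem}\label{lem:inv}
Let $\tau$ be any finite dimensional unitary representation of $K$, and let $\Phi$ be a Schwartz function with compact spectrum. Let $h\in H$ and $\Psi=\Phi-\lambda(h)\Phi$. Then $l^{D/2}\|\Psi_l\|_\infty\to0$.
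\end{lem}

\pf{Lemma \ref{lem:inv}} Let the spectrum of $\Phi$ lie in $\{|\xi|\le R\}$. Applying Proposition \ref{prop:smooth} to $\Psi_k$ with $k$ fixed gives
\[ \limsup_{l\to\infty}\,l^{D/2}\|\Psi_l\|_\infty\le C\|\overline{\Psi_k}\|_1, \]
with $C$ independent of $k$. By \eqref{eq:first} and \eqref{eq:L1}, it suffices to prove that $\|\overline{\Psi_k}\|_2=o(k^{-b/4})$. Let $T_\zeta=\pi_\zeta(\mu)$, with $\pi_\zeta$ as in \eqref{eq:pi}. Plancherel's theorem gives, for $j\le k$,
\begin{equation}\label{eq:planch}
\|\overline{\Psi_k}\|_2^2\le C\sup_{|\zeta|\le R}\|T_\zeta^j(I-\pi_\zeta(h))\|^2\int_{|\zeta|\le R}\|T_\zeta^{k-j}\|^2\,d\zeta .
\end{equation}

We first bound the integral. Let $w\ge0$ be a radial Schwartz function on $U$ with $w\ge1$ on $\{|\zeta|\le R\}$, and let $Z,Z'$ be independent copies of $Z_{k-j}$. The squared Hilbert--Schmidt norm of $T_\zeta^{k-j}$ is $\EE\operatorname{tr}\pi_\zeta(Z^{-1}Z')$. The trace of $\pi_\zeta(g)$ vanishes unless $\theta(g)$ is trivial on $U$, and in that case it equals $\operatorname{tr}\tau(\theta(g))\sum_\kappa e^{-i\kappa\zeta\cdot v(g)}$. Integrating against $w$ and using \eqref{eq:U}, we bound the integral in \eqref{eq:planch} by
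\[ C\,\EE\big|\hat w\big(Z'(0)_U-Z(0)_U\big)\big|\le C(k-j)^{-b/2}. \]

Next we show that the supremum in \eqref{eq:planch} tends to $0$ as $j\to\infty$. Fix $\zeta$ and a vector $\phi$, and put $\phi_j=(T_\zeta^*)^j\phi$. The operator $T_\zeta^*$ is the average of $\pi_\zeta$ for the law of $X_1^{-1}$, which has the same balanced words as $\mu$. The norms $\|\phi_j\|$ converge. Approximate $h^{-1}$ by a balanced word, and apply Lemma \ref{lem:words} with small neighborhoods, starting from $\phi_{j-m/2}$. Since $\pi_\zeta$ is continuous in norm, we obtain $(I-\pi_\zeta(h^{-1}))\phi_j\to0$.

Taking adjoints in finite dimension, we get $\|T_\zeta^j(I-\pi_\zeta(h))\|\to0$. These norms are continuous in $\zeta$ and nonincreasing in $j$. By Dini's theorem the convergence is uniform on $\{|\zeta|\le R\}$. Taking $j=\lfloor k/2\rfloor$ in \eqref{eq:planch} completes the proof. \done

\pf{Theorem \ref{Th:group}} For $g\in\gamma^lH$, let $\nu_{l,g}$ be $l^{D/2}$ times the law of $g^{-1}Z_l$. It is a measure on $H$. By \eqref{eq:upper},
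\begin{equation}\label{eq:tight}
\nu_{l,g}\{z:|z(0)-x|\le1\}\le C\qquad\text{for all }l,\ g\text{ and }x\in V .
\end{equation}
Take any sequence of pairs $(l,g)$ with $l\to\infty$. After passing to a subsequence, $\nu_{l,g}$ converges vaguely to a Radon measure $\nu$ on $H$, and $p(g(0)/\sqrt l)$ converges to a number $p_*$. It suffices to show that $\nu=p_*m_H$, for a Haar measure $m_H$ that does not depend on the sequence.

Let $\Phi$ be as in Lemma \ref{lem:inv}, and put $F(z)=\tau(\theta(z))\Phi(z^{-1}(0))$, the value of $\lambda(z)\Phi$ at $0$. For $h\in H$ we have
\[ \int\big(F(z)-F(zh)\big)\,d\nu_{l,g}(z)=l^{D/2}\,\tau(\theta(g))^{-1}\Psi_l(g(0))\longrightarrow0 . \]
The map $z\mapsto(\theta(z),z^{-1}(0))$ identifies $K\ltimes V$ with $K\times V$. The components of the functions $F$ include all products of a matrix coefficient of $K$ and a Schwartz function on $V$ with compact spectrum. By the Peter--Weyl theorem, their linear combinations approximate every element of $C_c(K\ltimes V)$ in the norm $\sup_z(1+|z(0)|)^{D+1}|F(z)|$. By \eqref{eq:tight}, this norm controls the integrals against all the measures $\nu_{l,g}$. Hence $\nu$ is invariant under right translation by $H$. So $\nu=c_*m_0$, where $m_0$ is a fixed Haar measure on $H$ and $c_*\ge0$.

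Since $f^*$ is radial, Lemma \ref{lem:one} and \eqref{eq:tight} give
\[ \int_Hf^*(z(0))\,d\nu(z)=\lim l^{D/2}f_l^*(g(0))=p_* . \]
By Lemma \ref{lem:clt} there is a sequence along which $g(0)/\sqrt l$ stays bounded, and for it $p_*>0$. So $\int_Hf^*(z(0))\,dm_0$ is finite and positive. Let $m_H$ be the multiple of $m_0$ for which this integral equals $1$. Then $\nu=p_*m_H$ for every sequence. \done

\pf{Theorem \ref{Th:space}} Since $H(0)\subset V$, we have $V=\RR^n$. The image of $m_H$ under $h\mapsto h(x_0)$ is an $H$-invariant Radon measure on $\RR^n$. By transitivity it is a multiple of Lebesgue measure, and by the right invariance of $m_H$ the multiple does not depend on $x_0$. The normalization of $m_H$ shows that the multiple is $1$.

Given $x$, choose $g\in\gamma^lH$ with $g(x_0)=x$. Then
\[ f(Z_l(x_0)-x)=F_{\theta(g)}(g^{-1}Z_l),\qquad\text{where }F_\kappa(h)=f\big(\kappa(h(x_0)-x_0)\big). \]
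The functions $F_\kappa$, $\kappa\in K$, are supported in a common compact set and form a compact family in the uniform norm. So by \eqref{eq:tight}, Theorem \ref{Th:group} holds for them uniformly in $\kappa$. Finally, $\int F_\kappa\,dm_H=\int f$ and $|g(0)-x|=|x_0|$, and $p$ is uniformly continuous. \done

\section{Construction of a resonant walk}\label{sec:example}

In this section we show that $|\xi_W|$ cannot be replaced by $|\xi|$ in Theorem \ref{Th:point}, even when $H$ is transitive and all moments are finite. On $\RR^3=\mathbb C\times\RR$ let
\[ X(w,y)=(e^{is}w+u,\ y+s), \]
where $s\in\RR$ and $u\in\mathbb C=\RR^2$ are independent standard Gaussians. Then $W=\mathbb C$ and $U=\RR$. The group $H$ consists of all maps of this form, so it is transitive.

Take $x_0=(1,0)$, and let $\sigma_l$ be the sum of the first $l$ angles. Given the angles, $Z_l(x_0)$ is $(e^{i\sigma_l},\sigma_l)$ plus an isotropic Gaussian in $\mathbb C$ with variance $l$ in each coordinate. The law of $\sigma_l$ modulo $2\pi$ is uniform up to an error $O(e^{-l/2})$. So at the frequency $\xi=(r,1)$ with $r$ real,
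\[ \EE e^{-i\xi\cdot Z_l(x_0)}=e^{-lr^2/2}\,\EE e^{-ir\cos\sigma_l-i\sigma_l}=-ie^{-lr^2/2}J_1(r)+O(e^{-l/2}), \]
where $J_1$ is the Bessel function. For $r=l^{-1/2}$ the modulus is asymptotic to $(2\sqrt{el})^{-1}$, although $|\xi|\ge1$. The rotation of $W$ cancels the oscillation in $U$. This is why Proposition \ref{prop:smooth} keeps the variable $y$ in physical space.

\section{Conclusion}\label{sec:conc}

Theorem \ref{Th:group} shows that a finite second moment is the only assumption needed for the local limit theorem on the Euclidean isometry group, as it is for translations. The arithmetic of the walk enters only through the closed subgroup $H$ and its coset $\gamma^lH$. The proof uses the moment assumption in three places: the centering, the bound \eqref{eq:moment} and the central limit theorem. It gives no rate of convergence, and it does not reach the small scales treated in \cite{Varju,LV} under stronger hypotheses. Lemma \ref{lem:words} uses no moments at all, so it would be interesting to know whether Proposition \ref{prop:smooth} has an analogue for steps in the domain of attraction of a stable law.

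\end{document}
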